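\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Coro}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\theoremstyle{definition}
\newtheorem{Eg}[Th]{Example}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\A{\mathbb{A}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fc{\mathfrak{c}}
\def\fl{\mathfrak{l}}
\def\fB{\mathfrak{B}}
\def\cX{\mathcal{X}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cK{\mathcal{K}}
\def\e{\mathsf{e}}
\def\Mb{\overline{M}}
\def\vir{\mathrm{vir}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
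\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\ch}{ch}

\title[Wild Hitchin spaces and vertex algebra characters]{Quantum Cohomology of Wild Hitchin Spaces and Characters of Vertex Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the characters of simply-laced affine vertex algebras and principal $W$-algebras at boundary admissible level count rational curves. Up to a power of the Euler function, each character is a specialization of the $J$-function of a wild Hitchin space at a $\C^*$-fixed point. This is an affine analogue of the quantum Hikita conjecture. For the proof we determine the quantum multiplication by divisors on these spaces, starting from an affine Weyl group symmetry.
\end{abstract}

\keywords{Quantum cohomology, affine Springer fiber, admissible representation, $W$-algebra, Calogero--Moser system}

\maketitle

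\section{Introduction}

The equivariant quantum cohomology of a symplectic resolution is expected to encode the representation theory of its symplectic dual. The quantum Hikita conjecture of Kamnitzer, McBreen and Proudfoot \cite{KMP} makes this precise: when the loop parameter $z$ is tied to the weight $\hbar$ of the symplectic form, the quantum $\mathcal D$-module should govern the characters of the quantized dual. The model case is the Springer resolution. Its quantum multiplication by divisors was computed by Braverman, Maulik and Okounkov \cite{BMO}. From that formula, Li, Su and Xiong \cite{LSX} deduced that the Weyl group acts on the quantum cohomology by ring automorphisms.

In this paper we pass from a simple group to its loop group. Let $G$ be simple, simply connected and simply laced, with Lie algebra $\fg$, rank $r$ and Coxeter number $h$. Let $d\geq1$ be prime to $h$. Bezrukavnikov, Boixeda Alvarez, McBreen and Yun \cite{BBMY} constructed a symplectic variety $X_d$ which retracts to the homogeneous affine Springer fiber of slope $d/h$. It parameterizes Higgs bundles on $\PP^1$ with a wild pole at $\infty$ and a parabolic structure at $0$. For $d>h$, removing the pole at $0$ gives a second symplectic variety $Y_d$. Both are integrable systems, and both have a $\C^*$-action with finitely many fixed points. In physics they are the Coulomb branches of Argyres--Douglas theories on a circle.

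The role of the quantized dual is played by the vertex algebra of the four-dimensional theory \cite{BLL}. For $X_d$ it is the simple affine vertex algebra $L_k(\fg)$ at the boundary admissible level $k=-h+h/d$. For $Y_d$ it is the simple principal $W$-algebra $\mathcal W_k(\fg)$. Fredrickson and Neitzke \cite{FN}, Fredrickson, Pei, Yan and Ye \cite{FPYY}, and Shan, Xie and Yan \cite{SXY} matched fixed points with simple modules, and weights at the fixed points with conformal weights. This accounts for the leading term of each character. We prove that Gromov--Witten theory supplies all the other terms.

For a fixed point $x$ of $X=X_d$ or $Y_d$, consider the $J$-function
\begin{equation}\label{eq:J}
J^X_x(q,z)=1+\sum_{\beta\neq0}q^\beta\,\ev_*\!\left(\frac{[\Mb_{0,1}(X,\beta)]^{\vir}}{z(z-\psi)}\right)\Big|_x .
\end{equation}
The degree $\beta$ of a curve in $X_d$ lies in the affine root lattice, and we put $p=q^\delta$. The degree of a curve in $Y_d$ is an integer $n$, recorded by $p^n$. Let $\varphi=\prod_{n\geq1}(1-p^n)$.

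\begin{Thm}[Theorem \ref{th:affine}]\label{A}
Let $x$ be a fixed point of $X_d$, and let $L(x)$ be the corresponding simple $L_k(\fg)$-module, of highest weight $\lambda$. Then $J^{X_d}_x$ is regular at $z=-\hbar$, and
$$\sum_\beta \dim L(x)_{\lambda-\beta}\;q^\beta=\varphi^{\dim X_d}\,J^{X_d}_x(q,-\hbar).$$
\end{Thm}

\begin{Thm}[Theorem \ref{th:W}]\label{B}
Let $x$ be a fixed point of $Y_d$, and let $\mathbf L(x)$ be the corresponding simple $\mathcal W_k(\fg)$-module, graded so that its lowest degree is $0$. Then $J^{Y_d}_x$ is regular at $z=-\hbar$, and
$$\sum_{n\geq0}\dim\mathbf L(x)_n\;p^n=\varphi^{\dim Y_d}\,J^{Y_d}_x(p,-\hbar).$$
\end{Thm}

Every simple $L_k(\fg)$-module in category $\cO$ and every simple $\mathcal W_k(\fg)$-module occurs. Thus the quantum connection at $z=-\hbar$ generates all differential equations shared by the characters (Corollary \ref{cor:D}). In the other direction, the theorems give closed formulas for descendant invariants in all degrees. For example, when $G=SL_2$, the variety $Y_5$ is an elliptic surface with one cuspidal fiber, and its two fixed points give the Rogers--Ramanujan products
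$$\varphi^2J^{Y_5}_x(p,-\hbar)=\prod_{n\equiv\pm1\,(5)}\frac1{1-p^n}\qquad\text{and}\qquad\prod_{n\equiv\pm2\,(5)}\frac1{1-p^n}.$$

Both theorems rest on the following quantum Chevalley formula. The affine Weyl group acts on the cohomology of $X_d$ by Demazure--Lusztig operators. We write $s_\alpha$ for its reflections and $t_\gamma$ for its translations. The finite roots form the set $R$, and the positive real affine roots form the set $\hat R^+$.

\begin{Thm}[Theorem \ref{th:chev}]\label{C}
Quantum multiplication by the divisor $D_\lambda$ on $X_d$ is
$$D_\lambda+\hbar\sum_{\alpha\in\hat R^+}(\lambda,\alpha)\frac{q^\alpha}{1-q^\alpha}(s_\alpha-1)
+\hbar\,\frac dh\,(\lambda,\delta)\sum_{m\geq1}\frac{mp^m}{1-p^m}\sum_{\alpha\in R}(t_{m\alpha}-1).$$
\end{Thm}

Our torus scales the symplectic form, so the stable basis used in \cite{LSX} is not available. We reverse the order of that paper: we first prove the Weyl group symmetry geometrically, by a deformation argument in the spirit of \cite{BMO}, and then derive the formula from it. Next we follow Kim's treatment of the flag variety \cite{Kim} and extract a second order equation for the $J$-function. It is the non-stationary elliptic Calogero--Moser equation, and it becomes the heat equation at $z=-\hbar$. A second use of the symmetry then proves Theorem \ref{A}. The variety $Y_d$ has a single Novikov variable and no such symmetry. We reach it through a Grothendieck--Springer map between deformations of $X_{d-h}$ and of $Y_d$.

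Several ingredients have appeared before. The Hecke algebra action on these affine Springer fibers goes back to Vasserot \cite{Va} and to Oblomkov and Yun \cite{OY}. The connection in Theorem \ref{C} is a form of Cherednik's double affine KZ connection \cite{Ch95}. The scalar equation was studied by Etingof and Kirillov \cite{EK}, and Negu\c{t} \cite{Ne} obtained it from affine Laumon spaces. For Higgs bundles without poles, Jiang and Tseng \cite{JT} showed that the quantum corrections are Lagrangian correspondences. The passage to anti-invariants in Section \ref{sec:W} is modeled on Su's formula for $T^*(G/P)$ \cite{Su}. For the differential equations of admissible characters from the vertex algebra side, see \cite{AvEL}. A different, conjectural route from the Coulomb branch to characters uses BPS wall-crossing \cite{CS}. We do not treat other slopes, or the intermediate parabolic structures that should correspond to non-principal $W$-algebras.

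Section \ref{sec:pre} collects the background. In Section \ref{sec:chev} we prove the symmetry and Theorem \ref{C}. Theorems \ref{A} and \ref{B} are proved in Sections \ref{sec:aff} and \ref{sec:W}. Appendix \ref{sec:app} verifies a shift identity for Demazure--Lusztig operators.

\section{Preliminaries}\label{sec:pre}

\subsection*{Notations}
Let $R\supset R^+$, $Q$, $W$ and $\rho$ be the roots, positive roots, root lattice, Weyl group and Weyl vector of $(\fg,\fh)$. Put $N=|R^+|=rh/2$. Let $\hat\fh^*=\fh^*\oplus\C\Lambda_0\oplus\C\delta$, with its standard form $(\,,)$. We denote the $\fh^*$-component of $y\in\hat\fh^*$ by $\bar y$. The real affine roots form the set $\hat R=R+\Z\delta$. The simple roots $\alpha_0,\dots,\alpha_r$ generate a lattice $\hat Q$ and a monoid $\hat Q_+$. We have $\delta=\sum a_i\alpha_i$ with $\sum a_i=h$.

The translations in $\hat W=W\ltimes Q$ are normalized by
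\begin{equation}\label{eq:t}
s_{-\alpha+b\delta}\,s_{\alpha+a\delta}=t_{(a+b)\alpha}\qquad(\alpha\in R).
\end{equation}
Define $\hat\rho$ by $(\hat\rho,\alpha_i)=1$ and $(\hat\rho,\hat\rho)=0$. We write $q^y=e^{-y}$, $q_i=q^{\alpha_i}$ and $p=q^\delta$, and we set $\partial_\lambda q^y=(\lambda,y)q^y$. The Weyl--Kac denominator is
$$A=q^{-\hat\rho}\varphi^r\prod_{\alpha\in\hat R^+}(1-q^\alpha)=\sum_{w\in\hat W}\sgn(w)\,q^{-w\hat\rho}.$$

\subsection{Admissible weights}
For $y\in\hat W\hat\rho/d$, let $\hat R_y=\{\alpha\in\hat R\mid(y,\alpha)\in\Z\}$, and let $W_y$ be its Weyl group. The weight $d\rho+h\Lambda_0$ is regular and integral of level $h$, so it is conjugate to $\hat\rho$ modulo $\C\delta$. Hence our orbit contains a point $y\equiv\rho+\frac hd\Lambda_0$. For this point $\hat R_y=R+d\Z\delta$ and $W_y=W\ltimes dQ$. Conjugating, we obtain two facts for every $y$ in the orbit.
\begin{enumerate}
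\item The roots $\alpha$ with $(y,\alpha)=1$ form a base $\beta_0,\dots,\beta_r$ of $\hat R_y$, and $\sum a_j\beta_j=d\delta$.
\item The group $W_y$ has index $d^r$ in $\hat W$. It consists of those $w$ with $\overline{wy}\in\bar y+Q$.
\end{enumerate}
Let $F=F_d$ be the set of $y$ for which all $\beta_j$ are positive. Each orbit $W_yy$ meets $F$ exactly once. Therefore $|F|=d^r$, and
\begin{equation}\label{eq:nonres}
\bar x-\bar x'\notin Q\qquad\text{for distinct }x,x'\in F.
\end{equation}
Let $F^\circ\subset F$ be the subset where no $\beta_j$ lies in $R$, or equivalently $\hat R_x\cap R=\emptyset$. It is stable under $W$, and it contains $\hat\rho/d$ if $d>h$.

The weights $x-\hat\rho$ with $x\in F$ are, modulo $\C\delta$, the principal admissible weights of level $k=-h+h/d$. Those with $x\in F^\circ$ are the nondegenerate ones.

\begin{Prop}[\cite{KW,A16} and \cite{FKW,A07,A15}]\label{prop:char}
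\mbox{}
\begin{enumerate}
\item The simple $L_k(\fg)$-modules in category $\cO$ are the modules $L(x)$ of highest weight $x-\hat\rho$, for $x\in F$. We have
$$\ch L(x)=A^{-1}\sum_{w\in W_x}\sgn(w)\,q^{-wx}.$$
\item For $d>h$, the simple $\mathcal W_k(\fg)$-modules $\mathbf L(x)$ are indexed by $x\in F^\circ/W$. We have
$$\chi_x:=\sum_n\dim\mathbf L(x)_n\,p^n=\varphi^{-r}\sum_{w\in W_x}\sgn(w)\,p^{(x-wx,\Lambda_0)}.$$
\end{enumerate}
\end{Prop}

\subsection{Wild Hitchin spaces}\label{sec:hitchin}
Let $\fg[t^{\pm1}]=\bigoplus_j\fg_j$ be the principal grading. Let $\fg_{\leq j}\subset\fg(\!(t^{-1})\!)$ be the associated filtration, and let $\mathbf G_{\leq j}$ be the corresponding groups for $j<0$. The space $\fg_d$ is spanned by $r+1$ root vectors. Their sum $\e$ is regular semisimple and elliptic. Its centralizer $\fc=\bigoplus\fc_j$ is commutative, and $\fg_j=\fc_j\oplus[\e,\fg_{j-d}]$.

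Consider $G$-bundles on $\PP^1$ with a $\mathbf G_{\leq-1}$-level structure at $\infty$ and a Higgs field $\theta\,dt/t$. We require $\theta$ to be regular on $\A^1$ and to lie in $\e+\fg_{\leq d-1}$ at $\infty$.
\begin{itemize}
\item The space $X_d^\dagger$ parameterizes such data together with a Borel subalgebra of the fiber at $0$ whose nilradical contains $\theta(0)$.
\item The space $Y_d^\dagger$ parameterizes such data with $\theta(0)=0$.
\item The subspaces $X_d\subset X_d^\dagger$ and $Y_d\subset Y_d^\dagger$ are defined by the condition $\theta\in\Ad(\mathbf G_{\leq-1})\e+\fg_{\leq0}$ at $\infty$.
\end{itemize}
An automorphism of a bundle with this level structure is unipotent. Since $\theta$ is generically regular semisimple, the Higgs bundles have no nontrivial automorphisms. The group $\C^*$ acts through the principal grading, combined with the scaling of $\theta$ that fixes $\e$. We denote the weight of this scaling by $\hbar$, and we pass to a finite cover of $\C^*$ when needed.

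Let $\fB$ be the stack of bundles with a $\mathbf G_{\leq-d-1}$-level structure at $\infty$ and a Borel reduction at $0$. The unipotent group $U=\mathbf G_{\leq-1}/\mathbf G_{\leq-d-1}$ acts on $T^*\fB$. The moment map is the component of $\theta$ in $\fg_1\oplus\dots\oplus\fg_d$. Thus $X_d$ is the symplectic reduction of $T^*\fB$ at the coadjoint orbit of $\e$. The same holds for $Y_d$ without the Borel reduction.

Put $V_d=\fc_1\oplus\dots\oplus\fc_{d-1}$. Each $U$-orbit in $\e+\fg_1+\dots+\fg_{d-1}$ meets $\e+V_d$ transversally at one point. The stabilizer of that point has Lie algebra $\fc_{-1}\oplus\dots\oplus\fc_{1-d}\oplus\fg_{-d}$. We may first reduce by the central subgroup $\exp\fg_{-d}$ and then restrict to the slice. This presents each of $X_d^\dagger$ and $Y_d^\dagger$ as the quotient of a symplectic space by a free action of a vector group, with moment map to $V_d$. The zero fibers are $X_d$ and $Y_d$, and $\C^*$ has no zero weight on $V_d$.

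\begin{Prop}[{\cite[Theorem 2.8.1 and its proof]{BBMY}}]\label{prop:BBMY}
The space $X_d$ is smooth and symplectic, of dimension $r(d-1)$. The Hitchin maps of $X_d$ and $X_d^\dagger$ are proper, and $\C^*$ contracts their affine bases to a point. The natural map from the affine Springer fiber $\Fl_\e$ in the affine flag variety $\Fl$ to the central fiber of $X_d$ is a universal homeomorphism.
\end{Prop}

The central fiber of $X_d^\dagger$ is proper and $\C^*$-stable, so it lies in $X_d$. Each integral affine weight $\lambda$ defines a line bundle $\cL_\lambda$ on the stack of parabolic bundles, restricting to the usual one on $\Fl$. If $\lambda$ is strictly dominant, then $\cL_\lambda$ is ample on the central fiber. By contraction it is ample over the whole base. Hence $X_d^\dagger$ is projective over an affine space.

The locus $\theta(0)=0$ in $X_d^\dagger$ is a $G/B$-bundle over $Y_d^\dagger$. So $Y_d^\dagger$ is also proper over the base, and the same argument shows that $\cL_{\Lambda_0}$ is relatively ample on it. We have $\dim Y_d=r(d-h-1)$.

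The \emph{degree} of a curve in $X_d$ is the element $\beta\in\hat Q$ with $\deg\cL_\lambda=(\lambda,\beta)$ for all $\lambda$. Flowing the curve into the central fiber shows that $\beta\in\hat Q_+\setminus0$. On $Y_d$ we use the degree of $\cL_{\Lambda_0}$.

We write $H(-)$ for equivariant cohomology tensored with $\C(\hbar)$. The point $w\in\hat W\subset\Fl$ lies in $\Fl_\e$ exactly when $x=w^{-1}\hat\rho/d$ lies in $F$. The Higgs field at this point is a sum of root vectors for $\beta_0,\dots,\beta_r$. So the fixed loci of $X_d$ and $Y_d$ are $F$ and $F^\circ/W$, as in \cite{SXY}. We normalize the classes $D_\lambda=c_1(\cL_\lambda)$, and define shifted classes $\Delta_\lambda$, by
\begin{equation}\label{eq:D}
D_\lambda|_x=\hbar(\lambda,x),\qquad\Delta_\lambda=D_\lambda-\hbar(\lambda,\hat\rho)\qquad(\lambda\in\hat\fh^*).
\end{equation}
In particular, $D_\delta=\hbar h/d$ is a scalar. Let $\cP=\C(\hbar)\otimes\Sym\fh^*$ be the polynomial ring in the symbols $D_\lambda$ for $\lambda\in\fh^*$. By \eqref{eq:nonres}, the maps $\cP\to H(X_d)$ and $\cP^W\to H(Y_d)$ are surjective.

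\subsection{Demazure--Lusztig operators}\label{sec:DL}
Write $X=X_d$. The bundles $\cL_\lambda$ define a torsor $\tilde\fB\to\fB$ under $\hat T=\hat Q\otimes\C^*$. Reduce $T^*\tilde\fB$ by $U$ at the orbit of $\e$, and divide by $\hat T$. The moment map of $\hat T$ gives a family
$$\cX\longrightarrow \mathsf B:=\Hom(\hat Q,\C)$$
with zero fiber $X$. The group $\C^*$ acts on $\mathsf B$ with weight $\hbar$.

Fix $i\in\{0,\dots,r\}$. Let $L_i\supset\hat T$ be the Levi factor of the $i$-th minimal parahoric subgroup of the centrally extended loop group. Using this parahoric at $0$ in the same construction, we obtain a stack $\bar\cX$ with a map to $[\fl_i^*/L_i]$. The map $\cX\to\bar\cX$ is the pullback of the Grothendieck resolution of $\fl_i^*$.

We replace $\bar\cX$ by the open locus where stabilizers are finite, hence trivial, and we replace $\cX$ by its preimage. This preimage contains $X$. A moment map is smooth where stabilizers are finite. So $\bar\cX\to[\fl_i^*/L_i]$ and $\cX\to\mathsf B$ are now smooth. We will not need $\cX$ to be separated.

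The zero section of $T^*\PP^1$ pulls back to a smooth divisor $E_i\subset X$ of class $\hbar-D_{\alpha_i}$. It is a $\PP^1$-bundle $E_i\to\bar E_i$ whose fibers have degree $\alpha_i$. Let $s_i$ be the operator on $H(X)$ given by the sum of the diagonal and $E_i\times_{\bar E_i}E_i$. On a polynomial $g$ in the $D_\lambda$, it acts by
\begin{equation}\label{eq:DL}
s_ig=g+\frac{\hbar-D_{\alpha_i}}{D_{\alpha_i}}(g-g^{s_i}),
\end{equation}
where $g^{s_i}$ is obtained by substituting $D_{s_i\lambda}$ for $D_\lambda$.

This is the polynomial representation of the degenerate double affine Hecke algebra \cite{Ch05}. The $s_i$ define an action of $\hat W$ fixing $1$, and
\begin{equation}\label{eq:hecke}
s_iD_\lambda-D_{s_i\lambda}s_i=\hbar(\lambda,\alpha_i),\qquad w(\Delta_\lambda)=\Delta_{w\lambda}.
\end{equation}
Iterating the first relation gives, for $\lambda\in\fh^*$ and $\gamma\in Q$,
\begin{equation}\label{eq:comm}
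[D_\lambda,t_\gamma]=(\lambda,\gamma)D_\delta\,t_\gamma-\hbar\sum_{\alpha\in R^+}(\lambda,\alpha)\frac{t_\gamma-t_{s_\alpha\gamma}}{1-t_{-\alpha}}\,s_\alpha.
\end{equation}
The action on $\cP$ preserves the filtration by degree, and $t_\gamma-1$ lowers the degree. We put
$$\tau_m=\sum_{\alpha\in R}(t_{m\alpha}-1).$$
This is a central element of $\C[\hat W]$.

\subsection{Quantum cohomology}
For $\beta\neq0$, define an operator $L_\beta$ on $H(X)$ by
$$\hbar L_\beta(\gamma)=\ev_{1*}\big(\ev_2^*\gamma\cap[\Mb_{0,2}(X,\beta)]^{\vir}\big).$$
Then $L_\beta1=0$, and the divisor axiom gives
\begin{equation}\label{eq:divisor}
D_\lambda*=D_\lambda+\hbar\sum_{\beta\neq0}(\lambda,\beta)q^\beta L_\beta .
\end{equation}
Put $\kappa=-\hbar/z$. For $x\in F$, define
$$\sigma_x(\gamma)=q^{\kappa(\hat\rho-x)}\Big(\gamma+\sum_{\beta\neq0}q^\beta\ev_{1*}\frac{\ev_2^*\gamma\cap[\Mb_{0,2}(X,\beta)]^{\vir}}{z-\psi_1}\Big)\Big|_x .$$
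These functionals form Givental's fundamental solution \cite{Gi}:
\begin{equation}\label{eq:qde}
z\,\partial_\lambda\sigma_x(\gamma)=\sigma_x(\Delta_\lambda*\gamma),\qquad\sigma_x(1)=q^{\kappa(\hat\rho-x)}J^X_x.
\end{equation}
The same definitions apply to $Y_d$, with the single divisor $\Theta=\Delta_{\Lambda_0}$ and the variable $p$.

\section{The quantum Chevalley formula and automorphisms}\label{sec:chev}

This section proves the following theorem for $X=X_d$.

\begin{Th}\label{th:chev}
For every $\lambda\in\hat\fh^*$,
$$D_\lambda*=D_\lambda+\hbar\sum_{\alpha\in\hat R^+}(\lambda,\alpha)\frac{q^\alpha}{1-q^\alpha}(s_\alpha-1)+\hbar\,\frac dh\,(\lambda,\delta)\sum_{m\geq1}\frac{mp^m}{1-p^m}\,\tau_m .$$
\end{Th}

The translations are unipotent. So these series converge to meromorphic functions on the domain $\{|p|<1\}$ in $\Hom(\hat Q,\C^*)$. As in \cite{LSX}, let $T_w=w\otimes w$ act simultaneously on cohomology classes and on functions of $q$.

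\begin{Coro}\label{cor:aut}
For $w\in\hat W$ we have $T_w(\Delta_\lambda*)T_w^{-1}=\Delta_{w\lambda}*$. Consequently, $T_w$ is an automorphism of the quantum cohomology ring with meromorphic coefficients.
\end{Coro}

\begin{proof}
Take $w=s_i$. By \eqref{eq:hecke}, the operator of cup product satisfies
$$s_i\Delta_\lambda s_i=\Delta_{s_i\lambda}+\hbar(\lambda,\alpha_i)(s_i-1).$$
The last term is cancelled through the identity $\frac{q_i^{-1}}{1-q_i^{-1}}=-1-\frac{q_i}{1-q_i}$. The other positive roots are permuted, and $\tau_m$ is central. This gives the first claim. The second follows because $T_w1=1$ and the divisors generate the ring.
\end{proof}

\subsection{Symmetry of the curve counts}

\begin{Lemma}\label{lem:basic}
\mbox{}
\begin{enumerate}
\item If a genus zero curve of degree $\beta$ lies in the fiber of $\cX$ over $\mu\in\mathsf B$, then $\mu(\beta)=0$.
\item Let $Z$ be a quasi-projective symplectic variety. A subvariety of $Z\times Z$ consisting of pairs joined by chains of rational curves has dimension at most $\dim Z$.
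\end{enumerate}
\end{Lemma}

\begin{proof}
(1) We may assume that the curve is $\PP^1$. Every $U$-torsor on $\PP^1$ is trivial, so the map lifts to $T^*\tilde\fB/\hat T$. The Liouville form then gives an invariant one-form on the induced $\hat T$-torsor over $\PP^1$, and this form restricts to $\mu$ on the fibers. Pull it back by a rational section and apply the residue theorem.

(2) There are countably many degrees, so each component of the subvariety is dominated by a family of two-pointed stable maps. After a generically finite base change, we may assume that the base $S$ is smooth and that the family is glued from copies of $\PP^1\times S$ along sections. Every two-form on $\PP^1\times S$ comes from $S$. Hence $\ev_1^*\omega=\ev_2^*\omega$, and the subvariety is isotropic.
\end{proof}

Let $\ell\subset\mathsf B$ be a line through $0$ on which $\beta$ is nonzero. By Lemma \ref{lem:basic}(1), all stable maps of degree $\beta$ to the smooth space $\cX_\ell$ land in $X$. Thus
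$$Z_{\beta,\ell}=\ev_*[\Mb_{0,2}(\cX_\ell,\beta)]^{\vir}$$
is a class of dimension $\dim X$ in $X\times X$. By Lemma \ref{lem:basic}(2), its support has dimension at most $\dim X$. It is therefore an actual cycle, and its non-equivariant class on the support determines its equivariant class.

The virtual class for $X$ is the Gysin restriction to $0\in\ell$ of the virtual class for $\cX_\ell$ \cite{BF}. On classes supported over $0$, this restriction is multiplication by $\hbar$. Hence $Z_{\beta,\ell}$ acts as $L_\beta$.

\begin{Prop}\label{prop:sym}
If $\beta\in\hat Q$ is not a multiple of $\alpha_i$, then $L_{s_i\beta}=s_iL_\beta s_i$.
\end{Prop}

\begin{proof}
Choose $\ell$ on which both $\beta$ and $\alpha_i$ are nonzero. Choose $\mu\in\mathsf B$ with $\mu(\beta)=0$ and $\mu(\alpha_i)\neq0$. Let $\cX_1\to\A^1$ be the smooth family whose fiber over $\eta$ is the restriction of $\cX$ to $\ell+\eta\mu$. Let $\cX_2\to\A^1$ be the analogous family for $s_i(\ell+\eta\mu)$.

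The reflection acts birationally on the Grothendieck resolution of $\fl_i^*$, as an Atiyah flop. Pull back the closure of its graph to obtain
$$\cX_1\xleftarrow{\ \pi_1\ }\Gamma\xrightarrow{\ \pi_2\ }\cX_2 .$$
The rank one model gives the following properties. The space $\Gamma$ is smooth over $\A^1$ and flat over the plane $\ell+\C\mu$, and both $\pi_j$ are projective. Away from the hyperplane $\alpha_i=0$, it is the graph of an isomorphism taking $\cL_\lambda$ to $\cL_{s_i\lambda}$. Over $0\in\mathsf B$, it is the cycle defining the operator $s_i$.

Let $M_1$, $M_2$ and $M$ be the stacks of two-pointed genus zero stable maps to the fibers of $\cX_1$, $\cX_2$ and $\Gamma$ over $\A^1$. We take the degrees to be $\beta$, $s_i\beta$ and $(\beta,s_i\beta)$, respectively. These are Deligne--Mumford stacks locally of finite type \cite{HR}. Only neighborhoods of their fibers over $\eta=0$ will matter, and these fibers are of finite type.

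The maps $M\to M_j$ are proper. Indeed, the fiber product with a family of stable maps $C_S\to\cX_j$ classifies stable maps of fixed degree to the projective $S$-scheme $C_S\times_{\cX_j}\Gamma$ which stabilize to $C_S$. Hence the map
$$M\longrightarrow M_1':=M_1\times_{\cX_1\times\cX_1}(\Gamma\times\Gamma)$$
is proper too, where the products are taken over $\A^1$.

For $\eta\neq0$, Lemma \ref{lem:basic}(1) places all curves in $M_1$ over the point $\eta\mu$, and all curves in $M_2$ over $\eta s_i\mu$. These points lie off the hyperplane $\alpha_i=0$. So over $\eta\neq0$, the stacks $M$, $M_1$, $M_1'$ and $M_2$ coincide and have the same relative virtual class.

Let $\zeta$ be the specialization of this class to the zero fiber of $M$. Specialization commutes with proper pushforward, and it can be computed from any extension of the class across $\eta=0$ \cite[\S20.3]{Fu}. Therefore $\zeta$ pushes forward to
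$$(\pi_1\times\pi_1)^![\Mb_{0,2}(\cX_\ell,\beta)]^{\vir}\ \text{ on }M_1',\qquad[\Mb_{0,2}(\cX_{s_i\ell},s_i\beta)]^{\vir}\ \text{ on }M_2 .$$
Evaluation is proper on the zero fibers. We obtain
$$Z_{s_i\beta,s_i\ell}=(\pi_2\times\pi_2)_*(\pi_1\times\pi_1)^!Z_{\beta,\ell}.$$
This holds in the Chow group of a closed set of pairs joined by chains of rational curves. By Lemma \ref{lem:basic}(2), it is an equality of cycles, so it holds equivariantly. Since $\Gamma$ is flat over the plane, the right side is the convolution $s_i\circ Z_{\beta,\ell}\circ s_i$.
\end{proof}

\begin{Lemma}\label{lem:rank1}
Every stable map of degree $m\alpha_i$, for $m\geq1$, lands in a fiber of $E_i\to\bar E_i$. Moreover, $L_{m\alpha_i}=\frac1m(s_i-1)$.
\end{Lemma}

\begin{proof}
The maps to fibers form a smooth closed substack. The normal bundle of $E_i$ has degree $-2$ on the fibers, and the tangent bundle of $\bar E_i$ is trivial on them. So this substack has the same tangent spaces as the whole moduli stack, and it is open.

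A $\C^*$-fixed stable map lies in the central fiber. Curves of degree $m\alpha_i$ in $\Fl$ lie in fibers of the $i$-th projection. Hence the substack contains every fixed point. Since every stable map flows to a fixed one, the substack is the whole moduli stack.

The obstruction bundle is now that of $T^*\PP^1$ in each fiber. The formula follows from the $SL_2$ case of \cite[Theorem 3.2]{BMO}.
\end{proof}

\subsection{Proof of Theorem \ref{th:chev}}
Let $\beta\in\hat Q_+\setminus\Z\delta$. Then $(\beta,\beta)>0$, so $(\beta,\alpha_i)>0$ for some $i$. If $\beta$ is a multiple of $\alpha_i$, then Lemma \ref{lem:rank1} applies. Otherwise Proposition \ref{prop:sym} replaces $\beta$ by $s_i\beta$, which has smaller height. Recall that $L_\beta=0$ outside $\hat Q_+$. By induction,
$$L_{m\alpha}=\tfrac1m(s_\alpha-1)\qquad(\alpha\in\hat R^+,\ m\geq1),$$
and $L_\beta=0$ for all other $\beta\notin\Z\delta$.

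It remains to compute $L_{n\delta}$. For $\lambda\in\fh^*$, the coefficient of $p^n$ in $[D_\lambda*,D_{\Lambda_0}*]=0$ reads
$$n[D_\lambda,L_{n\delta}]=-\hbar\sum_{\beta+\beta'=n\delta}(\lambda,\beta)(\Lambda_0,\beta')[L_\beta,L_{\beta'}].$$
The nonzero terms have $\beta=j(\alpha+a\delta)$ and $\beta'=j(-\alpha+b\delta)$, where $\alpha\in R$ and $m=a+b=n/j$. By \eqref{eq:t}, such a summand equals $b(\lambda,\alpha)(t_{-m\alpha}-t_{m\alpha})$.

For $\alpha>0$ the integer $b$ runs from $1$ to $m$, and for $\alpha<0$ it runs from $0$ to $m-1$. The two sums of these values of $b$ add up to $m^2$. Hence
$$n[D_\lambda,L_{n\delta}]=\hbar\sum_{m|n}m^2\sum_{\alpha\in R}(\lambda,\alpha)t_{m\alpha}.$$
On the other hand, \eqref{eq:comm} gives $[D_\lambda,\tau_m]=m\hbar\frac hd\sum_{\alpha\in R}(\lambda,\alpha)t_{m\alpha}$. So the difference of the two sides of
\begin{equation}\label{eq:imag}
nL_{n\delta}=\frac dh\sum_{m|n}m\,\tau_m
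\end{equation}
commutes with $\cP$. It also kills $1$, and therefore it is zero. Substituting into \eqref{eq:divisor} completes the proof.\qed

\section{Characters of affine vertex algebras}\label{sec:aff}

By homogeneity, we may set $\hbar=1$ in this section. Our goal is the following.

\begin{Th}\label{th:affine}
For $x\in F$, the coefficients of $\sigma_x$ are regular at $\kappa=1$. At this value,
$$\ch L(x)=\varphi^{r(d-1)}\sigma_x(1).$$
\end{Th}

By \eqref{eq:qde}, this is Theorem \ref{A}. It has the following consequence. Put
$$\nabla_\lambda=\partial_\lambda-\Delta_\lambda*{}+r(d-1)\,\partial_\lambda\log\varphi .$$

\begin{Coro}\label{cor:D}
A differential operator $P(q,\partial)$ with coefficients in $\C[\![q_0,\dots,q_r]\!]$ annihilates all the characters $\ch L(x)$ if and only if $P(q,\nabla)1=0$ in quantum cohomology.
\end{Coro}

\begin{proof}
We have $P(q,\partial)\ch L(x)=\varphi^{r(d-1)}\sigma_x(P(q,\nabla)1)$, and the $\sigma_x$ form a basis of linear functionals.
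\end{proof}

\subsection{The Calogero--Moser equation}
Let $\lambda_a$ and $\lambda^a$ be dual bases of $\hat\fh^*$. Put $\square=\sum_a\partial_{\lambda_a}\partial_{\lambda^a}$ and $\{f,g\}=\sum_a\partial_{\lambda_a}f\,\partial_{\lambda^a}g$.

\begin{Prop}\label{prop:CM}
The series $\Psi_x=\big(A\varphi^{r(d-1)}\big)^\kappa\sigma_x(1)$ satisfies
$$\square\Psi_x=2\kappa(\kappa-1)\sum_{\alpha\in\hat R^+}\frac{q^\alpha}{(1-q^\alpha)^2}\,\Psi_x .$$
\end{Prop}

\begin{proof}
Since $(x,x)=(\hat\rho,\hat\rho)=0$, the cup product satisfies $\sum_a\Delta_{\lambda_a}\Delta_{\lambda^a}=-2\Delta_{\hat\rho}$. Also $(s_\alpha-1)\Delta_\alpha=-2\Delta_\alpha$ and $\tau_m\Delta_\delta=0$. Theorem \ref{th:chev} therefore gives
$$\sum_a\Delta_{\lambda_a}*\Delta_{\lambda^a}=-2\Delta_{\hat\rho}-2\sum_{\alpha\in\hat R^+}\frac{q^\alpha}{1-q^\alpha}\Delta_\alpha .$$
By \eqref{eq:qde}, the series $f=\sigma_x(1)$ satisfies
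$$\square f+2\kappa\{\log(A\varphi^{-r}),f\}=0.$$
Now $\partial_\delta f=\kappa h(1-1/d)f$ and $\partial_\delta A=-hA$. The gradient of $\varphi$ is a multiple of the isotropic vector $\delta$. It follows that $g=\varphi^{\kappa r(d-1)}f$ satisfies $\square g+2\kappa\{\log A,g\}=0$.

The denominator identity gives $\square A=0$. Hence
$$\square(A^\kappa g)=-\kappa(\kappa-1)(\square\log A)\,A^\kappa g,$$
which is the stated equation.
\end{proof}

\subsection{Proof of Theorem \ref{th:affine}}
Apply \eqref{eq:qde} to the characteristic function of $x'\in F$. We obtain a recursion for the coefficient of $q^{\kappa(\hat\rho-x)+\beta}$, in which we divide by $(\lambda,\beta-\kappa x+\kappa x')$ for any $\lambda$ of our choice. By \eqref{eq:nonres}, we have $\beta-x+x'\neq0$ for $\beta\neq0$. So $\sigma_x$ is regular at $\kappa=1$.

From now on let $\kappa=1$. By Proposition \ref{prop:CM}, we have $\square\Psi_x=0$. Thus
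\begin{equation}\label{eq:support}
\Psi_x=\sum_yc_y\,q^{-y},\qquad y\in x-\hat Q_+,\quad(y,y)=0,\quad c_x=1.
\end{equation}
Each string $y+\Z\alpha_i$ contains at most two of these $y$.

For $x\in F$ and any $i$ there are two cases. If $(x,\alpha_i)\notin\Z$, then $s_ix\in F$. If $(x,\alpha_i)\in\Z$, then $\alpha_i$ is one of the $\beta_j$, so $(x,\alpha_i)=1$.

\begin{Lemma}\label{lem:reflect}
We have $s_i\Psi_x=\Psi_{s_ix}$ in the first case, and $s_i\Psi_x=-\Psi_x$ in the second.
\end{Lemma}

\begin{proof}
Let $j$ run over the indices other than $i$, and put
$$\cO=\C[q_i]_{(q_i)}[\![q_j]\!],\qquad\cK=\C(q_i)[\![q_j]\!][q_j^{-1}].$$
The operators $\Delta_\lambda*$ are defined over $\cO$. The reflection $s_i$ acts on $\cK$, and the computation in Corollary \ref{cor:aut} is valid over $\cK$.

By \eqref{eq:support}, we have $\Psi_x\in q^{-x}\cO$, so $\sigma_x(1)\in q^{\hat\rho-x}\cO$. By Nakayama's lemma, the class $1$ generates $H(X)\otimes\cO$ under the operators $\partial_\lambda-\Delta_\lambda*$. Hence all values of $\sigma_x$ lie in $q^{\hat\rho-x}\cO$. We obtain an isomorphism of modules with connection
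$$(\sigma_x)_{x\in F}:\ H(X)\otimes\cK\longrightarrow\bigoplus_{x\in F}q^{\hat\rho-x}\cK .$$
The space of horizontal maps $q^y\cK\to q^{y'}\cK$ is one-dimensional if $y-y'\in\hat Q$, and is zero otherwise.

By Corollary \ref{cor:aut}, the map $s_i\circ\sigma_x\circ T_{s_i}$ is horizontal, with values in $q^{s_i(\hat\rho-x)}\cK$. By \eqref{eq:nonres}, it is a multiple of $\sigma_{x'}$, where $x'=s_ix$ in the first case and $x'=x$ in the second. Evaluating at $1$ and using $s_iA=-A$, we get $s_i\Psi_x=c\,\Psi_{x'}$ for a constant $c$.

To find $c$, we compare the terms with $y\in x+\Z\alpha_i$. In the first case, the only isotropic point of this string is $x$, and likewise for $x'$. So $c=1$.

In the second case, $[E_i]|_x=0$. By Lemma \ref{lem:rank1}, the terms of $J^X_x$ of degree $m\alpha_i$ are pushed forward from $E_i$, so they vanish. Hence the part of $\Psi_x$ on the string is $q^{-x}(1-q_i)=q^{-x}-q^{-s_ix}$, and $c=-1$.
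\end{proof}

Extend the notation to the whole orbit by setting $\Psi_{wx}=\sgn(w)\Psi_x$ for $x\in F$ and $w\in W_x$. The lemma says that $s_i\Psi_y=\Psi_{s_iy}$ for all $y$ and $i$. So $w\Psi_y=\Psi_{wy}$ for all $w\in\hat W$. In particular, the formal sum $\Psi_x$ is anti-invariant under $W_x$.

Suppose $c_y\neq0$. Since $y$ has positive level, it is $W_x$-conjugate to a point which is dominant for $\beta_0,\dots,\beta_r$. Replace $y$ by this point. By anti-invariance, the integers $(y,\beta_j)$ are nonzero, so they are at least $1$. But
$$\sum_ja_j(y,\beta_j)=(y,d\delta)=h=\sum_ja_j .$$
Thus $(y,\beta_j)=1$ for all $j$, which means $y\in x+\C\delta$. Finally, $(y,y)=0$ forces $y=x$. Therefore $\Psi_x=\sum_{w\in W_x}\sgn(w)q^{-wx}$, and Proposition \ref{prop:char}(1) finishes the proof.\qed

\section{Characters of $W$-algebras}\label{sec:W}

Let $d>h$ and $Y=Y_d$. Put
$$d'=d-h,\qquad\hbar'=\hbar d'/d=\hbar-D_\delta .$$
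Let $\tau_m'$ be the operator $\tau_m$ on $\cP$ formed from \eqref{eq:DL} with $\hbar'$ in place of $\hbar$ and with the same $D_\delta$. It preserves $\cP^W$.

\begin{Th}\label{th:W}
\mbox{}
\begin{enumerate}
\item For $g\in\cP^W$, the quantum product on $Y$ satisfies
$$\Theta*g=\Theta g+\hbar\,\frac{d'}h\sum_{m\geq1}\frac{mp^m}{1-p^m}\,\tau'_mg .$$
\item For $x\in F^\circ$, the series $J^Y_x$ is regular at $z=-\hbar$, and $\chi_x=\varphi^{r(d-h-1)}J^Y_x(p,-\hbar)$.
\end{enumerate}
\end{Th}

\begin{Eg}
Let $G=SL_2$. Then $\mathcal W_k(\fg)$ is the Virasoro minimal model of type $(2,d)$. The series $\varphi^{d-3}J^Y_x(p,-\hbar)$ are the Andrews--Gordon products
$$\prod_{n\not\equiv0,\pm j\ (d)}(1-p^n)^{-1},\qquad 1\leq j\leq\tfrac{d-1}2 .$$
Take $d=5$, and shift $\Theta$ so that its two values are $\pm\hbar/10$. We have $\tau_m'\Theta=\frac85m^2\hbar$, so
$$\Theta*\Theta=\frac{\hbar^2}{100}\Big(1+240\sum_{m\geq1}\frac{m^3p^m}{1-p^m}\Big)=\frac{\hbar^2}{100}E_4 .$$
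The quantum differential equation is $(p\partial_p)^2f=\frac{\kappa^2}{100}E_4f$, a form of the Kaneko--Zagier equation \cite{KZ}. It gives
$$J^Y_x=1+\frac{12\kappa^2}{5\mp\kappa}\,p+\cdots .$$
At $\kappa=1$ the linear coefficients are $3$ and $2$, as the Rogers--Ramanujan products require.
\end{Eg}

\subsection{The Grothendieck--Springer map}
Put $\cN=Y_d^\dagger$. Since $\theta(0)=0$, the field $\vartheta=\theta/t$ is regular on $\A^1$. Its leading term at $\infty$ is $\e/t\in\fg_{d'}$. Let
$$\pi:\tilde\cN\longrightarrow\cN$$
classify the Borel subalgebras containing $\vartheta(0)$. This map is projective and $\C^*$-equivariant.

We use the Higgs field $\vartheta\,dt$ on $\cN$ and the Higgs field $\vartheta\,dt/t$ on $\tilde\cN$. As in Section \ref{sec:hitchin}, we obtain two smooth families of symplectic varieties,
$$\cN\longrightarrow V_d,\qquad\tilde\cN\longrightarrow V_{d'}\times\fh .$$
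Their zero fibers are $Y$ and $X_{d'}$, and the weights of the forms are $\hbar$ and $\hbar'$. The map to $\fh$ records the semisimple part of $\vartheta(0)$. Each total space is the quotient of a symplectic space by a free Hamiltonian action of a commutative group. For $\cN$ this is a vector group, and for $\tilde\cN$ it is the product of a vector group and the maximal torus of $G$.

Neither base has a zero weight. So restriction identifies $H(\cN)$ with $H(Y)$, and $H(\tilde\cN)$ with $H(X_{d'})$, compatibly with the two-point operators. Under these identifications, $\pi^*g=g$ for $g\in\cP^W$. We write $L^Y_n$ for the operators of $Y$, and $L'_\beta$ for those of $X_{d'}$, normalized by $\hbar'$.

\begin{Prop}\label{prop:GS}
For $n\geq1$, we have $\pi_*L'_{n\delta}\pi^*=|W|\,L^Y_n$.
\end{Prop}

\begin{proof}
Let $M=\Mb_{0,2}(\cN,n)$ and $\tilde M=\Mb_{0,2}(\tilde\cN,n\delta)$.

\medbreak\noindent
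{\bf Step 1: reduced cycles.} Let $f$ be a stable map with domain $C$ in either stack. It lands in a symplectic fiber. The symplectic form and the derivative of $f$ give a surjection
$$H^1(C,f^*T_{\mathrm{rel}})\longrightarrow H^1(C,\omega_C)=\C,$$
which kills the deformations of $C$ \cite[\S6]{KL}.

For a family of reductions by a commutative group, the symplectic form identifies the Kodaira--Spencer class with the Atiyah class of the torsor, up to sign. So the surjection sends the Kodaira--Spencer classes to the degree of this torsor on $C$. This degree vanishes for a vector group. It vanishes for the torus because $(\lambda,n\delta)=0$ for $\lambda\in\fh^*$.

We therefore get surjective cosections $\varsigma$ and $\tilde\varsigma$ of the obstruction sheaves of $M$ and $\tilde M$. By \cite{KL}, the intrinsic normal cone is supported in the kernel of any surjective cosection. Intersecting with the zero section of the kernel gives reduced classes of dimension $\dim\cN$. Their multiples by $\hbar$ and $\hbar'$ are the virtual classes.

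Let $Z$ and $\tilde Z$ be the pushforwards of the reduced classes under evaluation. They act as $L_n^Y$ and $L'_{n\delta}$. By Lemma \ref{lem:basic}(2), applied to the fibers, they are cycles of top dimension in their supports. It suffices to prove
\begin{equation}\label{eq:ZZ}
(\pi\times\pi)_*\tilde Z=|W|\,Z.
\end{equation}

\medbreak\noindent
{\bf Step 2: every component dominates $\fh/W$.} Over a proper closed subset of $\fh$, the pairs in $\tilde\cN$ joined by chains of rational curves have dimension less than $\dim\cN$. This follows again from Lemma \ref{lem:basic}(2), and it proves the claim for $\tilde Z$. For $Z$, it is enough to lift chains from $\cN$ to $\tilde\cN$.

Along a chain in $\cN$, the image of $\vartheta(0)$ in $\fh/W$ is constant. Fix a lift $\mu\in\fh$ of it. Over the function field of a component, the semisimple part of $\vartheta(0)$ is conjugate to $\mu$, by the theorems of Tsen and Steinberg. The nilpotent part lies in a Borel subalgebra of the centralizer defined over that field. So each component lifts to a rational curve over $\mu$. These lifts can be joined because Springer fibers are connected by chains of rational curves.

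\medbreak\noindent
{\bf Step 3: generic comparison.} Over the regular part of $\fh/W$, the map $\pi$ is the pullback of the covering $\fh\to\fh/W$. So every stable map in $M$ over this locus has $|W|$ lifts. The degrees $\beta$ of the lifts take finitely many values. The proof of Lemma \ref{lem:basic}(1) shows that $(\mu,\beta)=0$ for a lift over $\mu$. After removing finitely many hyperplanes from $\fh$, all lifts have degree $n\delta$.

Over the remaining open set, $\tilde M\to M$ is a $W$-torsor and the obstruction theories agree. Thus the corresponding open substack $\tilde M^\circ$ carries two surjective cosections, $\varsigma$ and $\tilde\varsigma$. We must show that they define the same cycle on $\Sigma=\ev(\tilde M^\circ)$.

Consider the cosection $(1-a)\varsigma+a\tilde\varsigma$ on $\tilde M^\circ\times\A^1$. Evaluation is proper. So the image of the degeneracy locus is closed in $\Sigma\times\A^1$, and it misses $a=0$ and $a=1$. On the complement, the reduced class pushes forward to a cycle of dimension $\dim\cN+1$. Since $\dim\Sigma\leq\dim\cN$, this cycle is pulled back from $\Sigma$. Its restrictions to $a=0$ and $a=1$ are therefore equal. Together with Step 2, this proves \eqref{eq:ZZ}.
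\end{proof}

\begin{proof}[Proof of Theorem \ref{th:W}(1)]
By \eqref{eq:imag} for $X_{d'}$, we have $nL'_{n\delta}=\frac{d'}h\sum_{m|n}m\tau'_m$. This operator preserves $\cP^W$. Since $\pi_*\pi^*=|W|$, Proposition \ref{prop:GS} shows that $nL_n^Y$ is given by the same formula.
\end{proof}

\subsection{Proof of Theorem \ref{th:W}(2)}
We now compare $Y$ with $X=X_d$, where Theorem \ref{th:affine} is available. Put
$$\Pi=\prod_{\alpha\in R^+}(\hbar-D_\alpha).$$
By \eqref{eq:DL}, this class is anti-invariant under $W$. It is nonzero exactly on $F^\circ$. The next lemma is a form of the Heckman--Opdam shift principle. Its proof is given in Appendix \ref{sec:app}.

\begin{Lemma}\label{lem:shift}
For $g\in\cP^W$, we have $\tau_m(\Pi g)=\Pi\,\tau'_mg$.
\end{Lemma}

Set $\hbar=1$ and $q^{\Lambda_0}=1$, and use $p,q_1,\dots,q_r$ as variables. The operator $\Delta_{\Lambda_0}*$ on $H(X)$ is regular at $q_1=\dots=q_r=1$. Let $K$ be its value there. On anti-invariant classes, $s_{\alpha+m\delta}=t_{-m\alpha}s_\alpha$ acts as $-t_{-m\alpha}$. Hence $\sum_{\alpha\in R}(s_{\alpha+m\delta}-1)$ acts as $-\tau_m-2rh$. Theorem \ref{th:chev}, Lemma \ref{lem:shift} and part (1) now give
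\begin{equation}\label{eq:K}
K(\Pi g)=\Pi\cdot(\Theta*g)+2rh\,(p\partial_p\log\varphi)\,\Pi g\qquad(g\in H(Y)),
\end{equation}
where $\Theta*g$ is the product on $Y$.

\medbreak\noindent
{\bf Step 1: restricting solutions.} We work modulo an arbitrary power of $p$, with $\kappa$ near $1$. The coefficients of $\sigma_x$ then solve a finite regular singular system in $q_1,\dots,q_r$. They converge for $0<|q_i|<1$, and by \eqref{eq:nonres} they are holomorphic in $\kappa$.

Restrict to the ray $q_1=\dots=q_r=e^{-\epsilon}$ with $\epsilon>0$. By \eqref{eq:qde}, the value $\sigma_x(v)$ is independent of $\epsilon$ whenever
\begin{equation}\label{eq:ray}
\frac{dv}{d\epsilon}=-\kappa\,\Delta_\rho*v=\Big(\frac{\kappa\,\Omega}{\epsilon}+O(1)\Big)v,\qquad\Omega=\sum_{\alpha\in R^+}(1-s_\alpha).
\end{equation}
The element $\Omega$ is central in $\C[W]$. Its eigenvalues lie in $[0,2N]$, and it acts by $2N$ on anti-invariants. By the Frobenius method, each $g\in H(Y)$ determines a unique solution of \eqref{eq:ray} of the form
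$$v_g=\epsilon^{2N\kappa}\big(\Pi g+O(\epsilon)\big),$$
where the bracket is holomorphic in $\epsilon$ and $\kappa$. For $x\in F$, put
$$\Phi_x(g)=\varphi^{2rh\kappa}\sigma_x(v_g)\in p^{\kappa e_x}\C[\![p]\!],\qquad e_x=(\hat\rho-x,\Lambda_0).$$

The quantum connection is flat. So $(p\partial_p-\kappa\Delta_{\Lambda_0}*)v_g$ is again a solution of \eqref{eq:ray}, with leading coefficient $-\kappa K(\Pi g)$. By \eqref{eq:K},
$$p\partial_p\Phi_x(g)=-\kappa\,\Phi_x(\Theta*g).$$
This is the quantum differential equation of $Y$.

At $p=0$, the operators $\Delta_\lambda*$ commute with cup product by $\cP^W$. Hence, for $x\in F^\circ$, the leading coefficient of $\Phi_x(g)$ is $c_x(\kappa)\,g|_x$, where $c_x$ is holomorphic near $\kappa=1$. For irrational $\kappa$, no two of the exponents $\kappa e_x$ differ by a nonzero integer. The leading coefficient then determines the solution. Therefore
\begin{equation}\label{eq:Phi}
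\Phi_x(1)=c_x(\kappa)\,p^{\kappa e_x}J_x^Y\qquad(x\in F^\circ).
\end{equation}

\medbreak\noindent
{\bf Step 2: the value at $\kappa=1$.} Write $q^\alpha=e^{-(u,\alpha)}$ for $\alpha\in R$. By Theorem \ref{th:affine}, for every $x\in F$,
$$\sigma_x(1)=\frac{a_x+O(u)}{\prod_{\alpha\in R^+}(u,\alpha)},\qquad a_x=p^{e_x}\varphi^{-rd-rh}\sum_{w\in W_x}\sgn(w)\,p^{(x-wx,\Lambda_0)}.$$
We claim that for $g\in\cP$ of degree at most $j$, and $u$ off the root hyperplanes,
\begin{equation}\label{eq:lead}
\sigma_x(g)(\epsilon u)=\epsilon^{-N-j}\big(a_x\,b_{g,j}(u)+O(\epsilon)\big),
\end{equation}
where $b_{g,j}$ is a rational function independent of $x$ and $p$.

This holds for $j=0$. For $\lambda\in\fh^*$, Theorem \ref{th:chev} and \eqref{eq:qde} give
$$\sigma_x(D_\lambda g)=-\partial_\lambda\sigma_x(g)-\sum_{\alpha\in R^+}(\lambda,\alpha)\frac{q^\alpha}{1-q^\alpha}\,\sigma_x\big((s_\alpha-1)g\big)+\sigma_x(g').$$
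Here $g'$ has degree at most $j$, and its coefficients are regular at $u=0$. The last term does not contribute to the order $\epsilon^{-N-j-1}$. The operations in the other terms involve neither $x$ nor $p$. So \eqref{eq:lead} follows by induction.

The same induction shows that $\sigma_x$ is meromorphic in $\epsilon$ on the ray $u=\epsilon\rho$. By \eqref{eq:ray}, the order of its pole is an eigenvalue of $\Omega$, so it is at most $2N$. Letting $\epsilon\to0$ in $\sigma_x(v_1)$, we obtain
$$\Phi_x(1)=\varphi^{2rh}\lim_{\epsilon\to0}\epsilon^{2N}\sigma_x(\Pi)=b\,\varphi^{2rh}a_x,\qquad b=b_{\Pi,N}(\rho).$$
Now $v_1\neq0$ because $F^\circ\neq\emptyset$, and the $\sigma_x$ form a basis of functionals. Hence $b\neq0$.

For $x\in F^\circ$, Proposition \ref{prop:char}(2) turns the last formula into
$$\Phi_x(1)=b\,p^{e_x}\varphi^{-r(d-h-1)}\chi_x .$$
Since $\chi_x=1+O(p)$, we get $c_x(1)=b\neq0$. By \eqref{eq:Phi}, the series $J_x^Y$ is regular at $\kappa=1$, where it equals $\varphi^{-r(d-h-1)}\chi_x$.\qed

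\appendix

\section{Proof of Lemma \ref{lem:shift}}\label{sec:app}

The identity is polynomial in $\hbar$ and $D_\delta$. We may therefore treat them as independent variables and work over $\Bbbk=\C(\hbar,D_\delta)$. Let $\mathcal F$ be the completion of $\Bbbk[Q]$ at the augmentation ideal. It acts on $\cP$ because $t_\gamma-1$ lowers the degree.

Let $\varepsilon:\cP\to\Bbbk$ be the evaluation $D_\lambda\mapsto\hbar(\lambda,\rho)$. By \eqref{eq:DL}, it is $W$-invariant. The pairing $(f,g)\mapsto\varepsilon(fg)$ identifies $\mathcal F$ with the dual of $\cP$. Indeed, this can be checked degree by degree at $\hbar=0$, where the $t_\gamma$ are ordinary shifts.

Under this identification $W$ acts on $\mathcal F$ in the usual way, and $\tau_m$ acts by multiplication. Write $t_\gamma=e^{-\gamma}$, and let $\mathsf d_\lambda e^\gamma=(\lambda,\gamma)e^\gamma$. By \eqref{eq:comm}, the transpose of $D_\lambda$ is $D_\delta\,\mathsf T_\lambda(c)$, where $c=-\hbar/D_\delta$ and
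$$\mathsf T_\lambda(c)=\mathsf d_\lambda+c\sum_{\alpha\in R^+}(\lambda,\alpha)\frac{1}{1-e^{-\alpha}}(1-s_\alpha)-c(\lambda,\rho)$$
is the Dunkl--Cherednik operator. Replacing $\hbar$ by $\hbar'$ replaces $c$ by $c+1$.

Let $A_\rho$ be the Weyl denominator of $R$. Multiplication by $A_\rho$ takes the symmetric Jacobi polynomials with parameter $c+1$ to the antisymmetric ones with parameter $c$, and it preserves their eigenvalues \cite[\S5]{Op}. Hence, for every $W$-invariant polynomial $g$ and every $f\in\mathcal F^W$,
$$g(\mathsf T(c))(A_\rho f)=A_\rho\,g(\mathsf T(c+1))f .$$

Transpose the isomorphism $f\mapsto A_\rho f$ from $\mathcal F^W$ to the anti-invariants of $\mathcal F$. We obtain an isomorphism from the anti-invariants of $\cP$ to $\cP^W$. It is $\cP^W$-linear, and it intertwines $\tau_m$ with $\tau'_m$.

The anti-invariants of $\cP$ contain $\Pi\,\cP^W$. Passing to the associated graded shows that they equal $\Pi\,\cP^W$. So our isomorphism is a nonzero scalar multiple of division by $\Pi$. The lemma follows.\qed

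\end{document}
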